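# Past and future in temporal logic: Separation with one exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of two classical theorems on linear temporal logic with *until* and *since*. Gabbay's separation theorem rewrites every formula as a boolean combination of past formulas and future formulas. As a consequence, past operators can be removed altogether. The known translations incur at least three exponentials, while the known lower bound is a single exponential.

We show that one exponential suffices, on finite and on infinite words. A formula with $n$ distinct subformulas has a separated equivalent of dag-size $2^{O(n)}$, which is optimal. It also has one of size $2^{O(n\log n)}$ when written out as a tree. In both cases the temporal operators are nested at most $n$ deep. As an application, counter-free deterministic automata translate into future temporal logic with a single exponential. The previous bounds were two exponentials on finite words and three on infinite words.

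## 1. Introduction

Let $\mathit{LTL}[\mathsf U,\mathsf S]$ be temporal logic with the operators *until* and *since*, interpreted in words. The formula $\alpha\,\mathsf U\,\beta$ moves to a later position where $\beta$ holds, and requires $\alpha$ at all positions in between. The operator $\mathsf S$ does the same towards the past. Kamp [Kam68] proved that this logic is as expressive as the first-order logic $\mathit{FO}[<]$.

Krebs, Lodaya, Pandya and Straubing [KLPS20] studied the fragments in which the condition on the positions in between is about letters or factors. They gave several formulations with equal expressive power and compared their succinctness. All of their temporal logics look in both directions. We ask how much succinctness the second direction provides in the full logic.

It provides no expressive power. Gabbay, Pnueli, Shelah and Stavi [GPSS80] showed that $\mathsf S$ is redundant for defining languages. Gabbay [Gab89] proved the stronger *separation theorem*: every formula is equivalent to a boolean combination of formulas that look only into the past and formulas that look only into the future.

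The cost of these theorems has remained open; see [Mar03, HR05]. Laroussinie, Markey and Schnoebelen [LMS02] proved that one exponential is necessary. Gabbay's rewriting procedure has no known elementary bound. The alternative is to build an automaton and translate it back into logic, and this takes at least three exponentials [Mar03, DDFR20, BLS22].

We prove that one exponential is also sufficient. The main difficulty is the nesting depth. The obvious way to remove a *since* below an *until* replaces the *until* by two nested ones. Removing $n$ past operators in this way produces depth $2^n$, and a tree of doubly exponential size. We instead represent the future of a position by a program of nested loops, which lists the later positions together with the truth values of subformulas there. Accounting for one more subformula increases the depth of this program by one.

In Section 2 we state the separation theorem, recall the lower bound and draw some consequences. Section 3 develops the programs, and Section 4 uses them to prove the theorem. In Section 5 we show that polynomially many past operators can follow the run of a counter-free automaton. Together with the separation theorem, this gives the translation from automata to logic.

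| Translation | Earlier upper bound | This paper | Lower bound |
|---|---|---|---|
| Separation and removal of the past, dag-size | at least 3 exponentials | $2^{O(n)}$ | $2^{\Omega(n)}$ [LMS02] |
| Separation and removal of the past, tree size | at least 3 exponentials | $2^{O(n\log n)}$ | $2^{\Omega(n)}$ [LMS02] |
| Counter-free DFA to future logic | 2 exponentials [Wil99] | $2^{O(N^3\log^2N)}$ | |
| Counter-free deterministic Muller automaton to future logic | 3 exponentials [BLS22] | $2^{O(N^3\log^2N)}$ | |

*Table 1. Our results and the best earlier bounds known to us. Here $n$ is the dag-size of the formula and $N$ is the number of states. The last two rows omit a factor for the alphabet.*

Table 1 summarizes the results. We do not determine whether the factor $\log n$ in the second row is needed, and we do not claim that the bounds for automata are optimal.

Better bounds were known for fragments: Oliveira and Rasga [OR21] analyse separation for restricted formulas, and Artale et al. [AGG+23] give a singly exponential translation of $\mathit{LTL}[\mathsf X,\mathsf F]$ into past logic. Place and Zeitoun [PZ25] study the hierarchy obtained by nesting the betweenness conditions of [KLPS20]. Our programs resemble the for-transducers of [Boj18], and the branches of a program resemble the normal forms in Rabinovich's proof of Kamp's theorem [Rab14]. The chain of sets of states in Section 5 comes from Zeiger's proof of the Krohn–Rhodes theorem [Zei67].

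## 2. Temporal logic and separation

### 2.1. Formulas and their size

A *word* is a map from a nonempty interval of $\mathbb Z$ to the subsets of a finite set of propositions. This covers finite words, $\omega$-words and two-way infinite words. Formulas are built from propositions, $\top$ and $\bot$ with $\neg,\wedge,\vee,\mathsf U$ and $\mathsf S$.

The formula $\alpha\,\mathsf U\,\beta$ holds at a position $x$ if $\beta$ holds at some $y>x$ and $\alpha$ holds at every $z$ with $x<z<y$. The operator $\mathsf S$ is its mirror image. We write $\mathsf F\beta=\top\,\mathsf U\,\beta$ and $\mathsf P\beta=\top\,\mathsf S\,\beta$. The invariance modalities of [KLPS20] are the case where $\alpha$ is a set of letters.

A *future* formula has no $\mathsf S$, and a *past* formula has no $\mathsf U$. A *separated* formula is a boolean combination of future and past formulas. Two formulas are *equivalent* if they agree at every position of every word. They are *initially equivalent* if they agree at the first position of every word that has one.

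The *size* of a formula is the number of nodes of its parse tree. Its *dag-size* is the number of its distinct subformulas. Its *depth* $d(\phi)$ is the nesting depth of $\mathsf U$ and $\mathsf S$. A subformula is *temporal* if its main connective is $\mathsf U$ or $\mathsf S$. It is *basic* if it is temporal or a proposition. We count basic subformulas without repetition, so their number is at most the dag-size.

The choice of strict operators is harmless. The next and previous operators, and the non-strict *until* and *since*, can each be defined with one basic subformula. Conversely, our $\mathsf U$ is a next operator applied to a non-strict *until*, so passing to that syntax at most doubles size, dag-size and depth.

### 2.2. The separation theorem

**Theorem 2.1.** *Let $\phi$ have $n$ basic subformulas, of which $t$ are temporal.*

*(a) $\phi$ is equivalent to a separated formula of dag-size $2^{O(n)}$ and depth at most $t$.*

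*(b) $\phi$ is equivalent to a separated formula of size $2^{O(n\log n)}$ and depth at most $t$.*

*(c) $\phi$ is initially equivalent to a future formula satisfying the bounds in (a), and to one satisfying the bounds in (b).*

The constructions are effective. The bounds do not depend on the size of the boolean parts of $\phi$, a fact we use in Section 5. We give the proof in Section 4.

The following result of [LMS02] shows that (a) is optimal, and that (b) is optimal up to the factor $\log n$ in the exponent. It needs only $\mathsf F$ and $\mathsf P$. We include a proof to make clear that it applies to dag-size.

**Proposition 2.2** ([LMS02]). *There are formulas $\psi_m$ of size $O(m)$ such that every future or separated formula initially equivalent to $\psi_m$ has dag-size $\Omega(2^m)$.*

*Proof.* Put $\hat p=\mathsf P(p\wedge\neg\mathsf P\top)$. At every position after the first, $\hat p$ gives the value of $p$ at the first position. Let

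$$\psi_m=\neg\mathsf F\Big(\bigwedge_{i=1}^m(p_i\leftrightarrow\hat p_i)\ \wedge\ \neg(p_0\leftrightarrow\hat p_0)\Big).$$

At a first position all $\mathsf S$-formulas are false, so it suffices to consider a future formula $\theta$. Suppose it has $s$ distinct subformulas.

Write a letter as $(v,b)$, where $v\in\{0,1\}^m$ gives $p_1,\dots,p_m$ and $b$ gives $p_0$. For $f:\{0,1\}^m\to\{0,1\}$, let $w_f$ list the letters $(v,f(v))$. Then $(v,b)w_f$ satisfies $\psi_m$ if and only if $f(v)=b$.

The truth of $\theta$ in $(v,b)w_f$ is determined by $(v,b)$ and by the values of its subformulas at the start of $w_f$. These $s$ bits therefore determine $f$, and so $s\ge 2^m$. Repeating $w_f$ forever gives the same bound for $\omega$-words. ∎

Theorem 2.1 also has a mirror image, which removes the future. Call a formula *positive* if it is built from $\top$, $\bot$, propositions and negated propositions using $\wedge$, $\vee$ and $\mathsf U$. These are the usual syntactic co-safety formulas.

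**Corollary 2.3.** *Let $\phi$ have $n$ basic subformulas. There is a past formula $\pi$ of dag-size $2^{O(n)}$, and also one of size $2^{O(n\log n)}$, with the following properties.*

*(i) A finite word satisfies $\phi$ at its first position if and only if it satisfies $\pi$ at its last position.*

*(ii) If $\phi$ is positive, then on $\omega$-words $\phi$ is initially equivalent to $\pi\vee\mathsf F\pi$.*

*Proof.* For (i), apply the mirror image of Theorem 2.1(c) to $(\phi\wedge\neg\mathsf P\top)\vee\mathsf P(\phi\wedge\neg\mathsf P\top)$.

For (ii), use induction on positive formulas. One that holds at a position of a finite word holds there in every extension. One that holds at a position of an $\omega$-word holds there in all sufficiently long prefixes. Thus an $\omega$-word satisfies $\phi$ if and only if some finite prefix does. ∎

## 3. Loop programs

### 3.1. Programs and their output

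Let $\Lambda$ be a finite set of *labels*. *Programs* over $\Lambda$ are given by

$$E\ ::=\ \mathsf{skip}\ \mid\ \mathsf{out}(\ell)\ \mid\ E\,;E\ \mid\ [\theta]E\ \mid\ \mathsf{for}_\gamma\,E,$$

where $\ell\in\Lambda$, and the *tests* $\theta,\gamma$ are future formulas. Sequencing binds least tightly.

Fix a word. A program $E$ run at a position $x$ outputs a sequence $E(x)$ of labels, as follows.

- $\mathsf{skip}$ outputs nothing, and $\mathsf{out}(\ell)$ outputs $\ell$.
- $E_1;E_2$ outputs $E_1(x)$ followed by $E_2(x)$. Both parts run at the same position.
- $[\theta]E$ outputs $E(x)$ if $\theta$ holds at $x$, and nothing otherwise.
- $\mathsf{for}_\gamma E$ outputs the concatenation of the sequences $E(y)$, in increasing order of $y$. Here $y$ runs over the *range* of the loop: all $y>x$ such that $\gamma$ holds at every position strictly between $x$ and $y$.

Outputs are well-ordered sequences. Those we ultimately need have length at most $\omega$.

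For a loop $L=\mathsf{for}_\gamma E$, we define the *rest* of the loop to be

$$R=[\gamma]\,L.$$

If $y$ is in the range of $L$ at $x$, then $R(y)$ is exactly the part of $L(x)$ produced by the iterations after $y$. Thus the remainder of a loop can be described at $y$ without knowing where the loop began. In the equations below, $L$ and $R$ always have this meaning.

The *depth* of a program is defined by

$$d(\mathsf{skip})=d(\mathsf{out}(\ell))=0,\qquad d(E_1;E_2)=\max\{d(E_1),d(E_2)\},$$

$$d([\theta]E)=\max\{d(\theta),d(E)\},\qquad d(\mathsf{for}_\gamma E)=1+\max\{d(\gamma),d(E)\}.$$

In particular $d(R)=d(L)$.

The *size* $\|E\|$ counts the nodes of $E$ and of all its tests, written as trees. The *dag-size* counts the distinct subprograms and the distinct subformulas of tests. The *height* $h(E)$ is the number of nodes on a longest branch of $E$, not descending into tests.

### 3.2. Questions about the output

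For the rest of this section, fix disjoint sets $D_0,D_1\subseteq\Lambda$. A label in $D_b$ is *decisive*, with *value* $b$.

We associate future formulas $\mathrm{Some}(E)$, $\mathrm{First}_b(E)$ and $\mathrm{Last}_b(E)$ with each program $E$ and each $b\in\{0,1\}$. All three are $\bot$ for $\mathsf{skip}$. The formula $\mathrm{Some}(\mathsf{out}(\ell))$ is $\top$ if $\ell$ is decisive, and $\bot$ otherwise. The formulas $\mathrm{First}_b(\mathsf{out}(\ell))$ and $\mathrm{Last}_b(\mathsf{out}(\ell))$ are $\top$ if $\ell\in D_b$, and $\bot$ otherwise. For $[\theta]E$, each formula is the conjunction of $\theta$ with the corresponding formula for $E$. The remaining cases are

$$\begin{aligned}
\mathrm{Some}(E_1;E_2)&=\mathrm{Some}(E_1)\vee\mathrm{Some}(E_2),\\
\mathrm{First}_b(E_1;E_2)&=\mathrm{First}_b(E_1)\vee\big(\neg\mathrm{Some}(E_1)\wedge\mathrm{First}_b(E_2)\big),\\
\mathrm{Last}_b(E_1;E_2)&=\mathrm{Last}_b(E_2)\vee\big(\mathrm{Last}_b(E_1)\wedge\neg\mathrm{Some}(E_2)\big),\\[3pt]
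\mathrm{Some}(L)&=\gamma\ \mathsf U\ \mathrm{Some}(E),\\
\mathrm{First}_b(L)&=\big(\gamma\wedge\neg\mathrm{Some}(E)\big)\ \mathsf U\ \mathrm{First}_b(E),\\
\mathrm{Last}_b(L)&=\gamma\ \mathsf U\ \big(\mathrm{Last}_b(E)\wedge\neg\mathrm{Some}(R)\big).
\end{aligned}$$

**Lemma 3.1.** *$\mathrm{Some}(E)$ holds at $x$ if and only if $E(x)$ contains a decisive label. $\mathrm{First}_b(E)$ holds at $x$ if and only if $E(x)$ has a first decisive label and its value is $b$. The same is true of $\mathrm{Last}_b(E)$, with "last" in place of "first".*

*Proof.* We use induction on $E$, treating $\mathrm{Some}$ first. Only loops need comment. The formula $\gamma\,\mathsf U\,\theta$ says that $\theta$ holds somewhere in the range of $L$. The first decisive label of $L(x)$ is the first one of an iteration that is preceded by no iteration with a decisive label. The last decisive label is the last one of an iteration $y$ for which $R(y)$ has none. ∎

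### 3.3. Tagging from the left

Let $s$ be a sequence of labels of length at most $\omega$. Its *head* is its prefix up to and including the first decisive label, or all of $s$ if there is none. Its *tail* is the remainder.

Every element of the tail has a nearest decisive label strictly to its left. The *left tag* of the element is the value of that label. Tagging $\ell$ with $b$ means replacing it by $(\ell,b)$.

We define programs $\mathrm{Head}_b(E)$ and $\mathrm{Tail}(E)$ over $\Lambda\times\{0,1\}$. Both operations send $\mathsf{skip}$ to $\mathsf{skip}$ and commute with $[\theta]$. The other cases are

$$\begin{aligned}
\mathrm{Head}_b(\mathsf{out}(\ell))&=\mathsf{out}(\ell,b),\\
\mathrm{Head}_b(E_1;E_2)&=\mathrm{Head}_b(E_1)\,;\ [\neg\mathrm{Some}(E_1)]\,\mathrm{Head}_b(E_2),\\
\mathrm{Head}_b(L)&=\mathsf{for}_{\gamma\wedge\neg\mathrm{Some}(E)}\ \mathrm{Head}_b(E),\\[3pt]
\mathrm{Tail}(\mathsf{out}(\ell))&=\mathsf{skip},\\
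\mathrm{Tail}(E_1;E_2)&=\mathrm{Tail}(E_1)\,;\ \mathrm{Right}(E_1,E_2)\,;\ \mathrm{Tail}(E_2),\\
\mathrm{Tail}(L)&=\mathsf{for}_\gamma\big(\mathrm{Tail}(E)\,;\ \mathrm{Right}(E,R)\big),
\end{aligned}$$

where

$$\mathrm{Right}(E,E')=[\mathrm{Last}_0(E)]\,\mathrm{Head}_0(E')\,;\ [\mathrm{Last}_1(E)]\,\mathrm{Head}_1(E').$$

The equation for $\mathrm{Tail}(L)$ is the crucial one. It inserts a new loop, namely the one in $\mathrm{Head}_b(R)$. Below that loop only $\mathrm{Head}$ is applied, and $\mathrm{Head}$ inserts no loops. So every branch gains at most one loop, however many it had before.

**Lemma 3.2.** *Suppose $E(x)$ has length at most $\omega$. Then $\mathrm{Head}_b(E)$ outputs at $x$ the head of $E(x)$, with every element tagged $b$. The program $\mathrm{Tail}(E)$ outputs the tail of $E(x)$, with its left tags.*

*Proof.* We use induction on the program, first for $\mathrm{Head}$ and then for $\mathrm{Tail}$. Every subprogram that is actually run outputs a factor of $E(x)$, so the hypothesis on length is inherited. The cases $\mathsf{skip}$, $\mathsf{out}$ and $[\theta]$ are immediate.

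The head of a concatenation consists of the heads of its factors, up to and including the first factor that has a decisive label. This is what the two equations for $\mathrm{Head}$ say.

Now consider the tail of $s_1s_2$, where $s_i=E_i(x)$. There are three cases.

- If $s_1$ has no decisive label, this is the tail of $s_2$. The first two parts of the program output nothing.
- If $s_1$ has a last decisive label, with value $b$, the tail consists of the tail of $s_1$, the head of $s_2$ and the tail of $s_2$. The elements of the middle part have left tag $b$, and $\mathrm{Right}(E_1,E_2)$ outputs exactly this part. The other two parts keep their own left tags.
- If $s_1$ has decisive labels but no last one, then it is infinite, so $s_2$ is empty. The last two parts of the program output nothing.

Finally, consider a loop $L=\mathsf{for}_\gamma E$. Call an iteration $y$ *active* if $E(y)$ has a decisive label. An inactive iteration of $\mathrm{Tail}(L)$ outputs nothing.

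An active iteration $y$ outputs the tail of $E(y)$, followed by the head of $R(y)$. The argument above, applied to $E(y)R(y)$, shows that the tags are correct. This stretch starts just after the first decisive label of $E(y)$. It ends with the first decisive label of the next active iteration, or runs to the end of $L(x)$ if there is none. The stretches of the active iterations therefore partition the tail of $L(x)$, in order. ∎

**Example.** Let $E$ be a loop over all later positions that outputs their letters. To follow $p\,\mathsf S\,q$, let $D_1$ consist of the letters satisfying $q$, and let $D_0$ consist of those satisfying $\neg p\wedge\neg q$. Then $\mathrm{Head}_b(E)$ runs up to the first decisive position. The program $\mathrm{Tail}(E)$ visits every decisive position, and from each one runs up to the next. Asking whether the tail contains a letter that satisfies $r$ and has tag $1$ gives, after simplification, the familiar formula $\mathsf F\big(q\wedge((p\wedge\neg q)\,\mathsf U\,r)\big)$.

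### 3.4. Tagging from the right

An element of a sequence is *closed* if some decisive label lies strictly to its right, and *open* otherwise. The closed elements form a prefix. The *right tag* of a closed element is the value of the nearest decisive label strictly to its right.

We define programs $\mathrm{Open}_b(E)$ and $\mathrm{Closed}(E)$. Again both operations send $\mathsf{skip}$ to $\mathsf{skip}$ and commute with $[\theta]$. The other cases are

$$\begin{aligned}
\mathrm{Open}_b(\mathsf{out}(\ell))&=\mathsf{out}(\ell,b),\\
\mathrm{Open}_b(E_1;E_2)&=[\neg\mathrm{Some}(E_2)]\,\mathrm{Open}_b(E_1)\,;\ \mathrm{Open}_b(E_2),\\
\mathrm{Open}_b(L)&=\mathsf{for}_\gamma\,[\neg\mathrm{Some}(R)]\,\mathrm{Open}_b(E),\\[3pt]
\mathrm{Closed}(\mathsf{out}(\ell))&=\mathsf{skip},\\
\mathrm{Closed}(E_1;E_2)&=\mathrm{Closed}(E_1)\,;\ \mathrm{Left}(E_1,E_2)\,;\ \mathrm{Closed}(E_2),\\
\mathrm{Closed}(L)&=\mathsf{for}_\gamma\big(\mathrm{Closed}(E)\,;\ \mathrm{Left}(E,R)\big),
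\end{aligned}$$

where

$$\mathrm{Left}(E,E')=[\mathrm{First}_0(E')]\,\mathrm{Open}_0(E)\,;\ [\mathrm{First}_1(E')]\,\mathrm{Open}_1(E).$$

**Lemma 3.3.** *$\mathrm{Open}_b(E)$ outputs at $x$ the open elements of $E(x)$, tagged $b$. The program $\mathrm{Closed}(E)$ outputs the closed elements of $E(x)$, with their right tags.*

*Proof.* Let $s$ be a factor of a sequence, and let $s'$ be everything after it. An element that is closed in $s$ is closed in the whole sequence, with the same right tag. An element that is open in $s$ remains open if $s'$ has no decisive label. Otherwise it becomes closed, and its tag is the value of the first decisive label of $s'$.

Apply this with $(s,s')=(E_1(x),E_2(x))$ for a sequential composition, and with $(s,s')=(E(y),R(y))$ for each iteration of a loop. The lemma follows by induction. ∎

### 3.5. The cost of tagging

Let $E^+$ denote any one of the three programs

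$$\mathrm{Head}_0(E);\mathrm{Tail}(E),\qquad \mathrm{Head}_1(E);\mathrm{Tail}(E),\qquad \mathrm{Closed}(E);\mathrm{Open}_0(E).$$

When $E(x)$ has length at most $\omega$, each of them outputs all of $E(x)$, in order, with tags.

**Lemma 3.4.** *There is an absolute constant $c$ such that the following hold for every program $E$.*

*(i) $d(E^+)\le d(E)+1$ and $d(\mathrm{First}_1(E))\le d(E)$.*

*(ii) The dag-sizes of $E^+$ and $\mathrm{First}_1(E)$ are at most $c$ times that of $E$.*

*(iii) The sizes of $E^+$ and $\mathrm{First}_1(E)$ are at most $c\,h(E)^2\,\|E\|$.*

*Proof.* (i) Induction on the defining equations shows that $\mathrm{Some}$, $\mathrm{First}$ and $\mathrm{Head}$ do not increase depth.

We claim that each of $\mathrm{Last}$, $\mathrm{Open}$, $\mathrm{Tail}$ and $\mathrm{Closed}$ increases depth by at most one, and we prove this for the four in that order. For sequencing and tests the inductive step is immediate.

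For a loop $L=\mathsf{for}_\gamma E$, the result is one *until* or one loop placed above ingredients of three kinds:

- the test $\gamma$;
- objects associated with $E$, of depth at most $d(E)+1\le d(L)$;
- $\mathrm{Some}(R)$, $\mathrm{First}_b(R)$ or $\mathrm{Head}_b(R)$, of depth at most $d(R)=d(L)$.

So the result has depth at most $d(L)+1$.

(ii) For each distinct subprogram of $E$, the equations introduce a bounded number of new nodes. Everything else they mention is an old test, or an object associated with the same subprogram or with an immediate subprogram.

(iii) Arrange the operations in three tiers:

1. $\mathrm{Some}$;
2. $\mathrm{First}$, $\mathrm{Last}$, $\mathrm{Head}$ and $\mathrm{Open}$;
3. $\mathrm{Tail}$ and $\mathrm{Closed}$.

The equation for an operation at a subprogram $G$ contains exactly one copy of that same operation for each immediate subprogram of $G$. Apart from these copies, it contains a bounded number of symbols, of copies of the test of $G$, and of objects of lower tiers associated with $G$ or its immediate subprograms.

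The first tier therefore has size $O(\|E\|)$. Each node of $E$, including each node of a test, lies in at most $h(E)$ occurrences of subprograms. Hence $\sum_G\|G\|\le h(E)\|E\|$, where the sum is over these occurrences. It follows that the second tier has size $O(h(E)\|E\|)$, and the third has size $O(h(E)^2\|E\|)$. ∎

Tagging can multiply the height by a constant, because it lengthens sequential compositions. The next lemma repairs this.

**Lemma 3.5.** *Let $E$ be a program of size at most $S$, where $S\ge2$. There is a program with the same output at every position of every word, of depth at most $d(E)$, size $O(S\log S)$ and height $O((d(E)+1)\log S)$.*

*Proof.* List from left to right the maximal subprograms $G_1,\dots,G_r$ of $E$ that have the form $\mathsf{skip}$, $\mathsf{out}$ or $\mathsf{for}$. Each test $[\theta]$ above them governs an interval of this list. The output of $E$ at $x$ is the concatenation of those $G_i(x)$ for which all governing tests hold at $x$.

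Form a balanced binary tree of sequential compositions with leaves $G_1,\dots,G_r$. Given an interval of the list, consider the maximal nodes all of whose leaves lie in it. These nodes partition the interval, and there are at most two of them on each level. Attach each test to the $O(\log S)$ nodes obtained in this way from its interval. Then guard each node by the conjunction of the tests attached to it.

This preserves the output, and the part of the program above the $G_i$ now has height $O(\log S)$. Treat the body of each loop $G_i$ in the same way, recursively.

Every test is copied $O(\log S)$ times in all, and remains below the same loops as before. This gives the bounds on size and depth. Loops are nested at most $d(E)$ deep, which gives the bound on height. ∎

## 4. Proof of Theorem 2.1

List the basic subformulas of $\phi$ as $\chi_1,\dots,\chi_n$. Put the $m=n-t$ propositions first, and put each temporal subformula after its own subformulas. The two arguments of a temporal $\chi_i$ are then boolean combinations of $\chi_1,\dots,\chi_{i-1}$.

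Let $\mathrm{tp}_i(y)\in\{0,1\}^i$ list the truth values of $\chi_1,\dots,\chi_i$ at the position $y$. For $\ell\in\{0,1\}^m$, let $\lambda_\ell$ be the conjunction of literals which says that $\mathrm{tp}_m$ equals $\ell$.

The plan is to guess $\mathrm{tp}_n(x)$, and to verify the guess by one future formula and one past formula.

### 4.1. Listing the future

Fix a guess $\tau\in\{0,1\}^n$. For $m\le i\le n$ we define a program $E_i$ with labels in $\{0,1\}^i$.

The program $E_m$ is a loop $\mathsf{for}_\top$ whose body is the sequential composition of the programs $[\lambda_\ell]\,\mathsf{out}(\ell)$, for all $\ell\in\{0,1\}^m$. It has depth $1$ and size $2^{O(n)}$.

Suppose $E_{i-1}$ is defined, and $\chi_i$ is $\alpha\,\mathsf U\,\beta$ or $\alpha\,\mathsf S\,\beta$. A label in $\{0,1\}^{i-1}$ determines truth values for $\alpha$ and $\beta$. Let $D_1$ consist of the labels satisfying $\beta$, and let $D_0$ consist of those satisfying $\neg\alpha\wedge\neg\beta$. With these decisive labels, put

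$$E_i=\begin{cases}\mathrm{Closed}(E_{i-1})\,;\ \mathrm{Open}_0(E_{i-1})&\text{if }\chi_i=\alpha\,\mathsf U\,\beta,\\[2pt] \mathrm{Head}_b(E_{i-1})\,;\ \mathrm{Tail}(E_{i-1})&\text{if }\chi_i=\alpha\,\mathsf S\,\beta.\end{cases}$$

In the second case, $b$ is the value of $\beta\vee(\alpha\wedge\chi_i)$ under $\tau$. In the first case we also put $\theta_i=\mathrm{First}_1(E_{i-1})$, using the same $D_0$ and $D_1$.

**Lemma 4.1.** *Suppose $\tau$ agrees with $\mathrm{tp}_n(x)$ in its first $i$ coordinates, where $m\le i\le n$. Then $E_i(x)$ is the sequence of the labels $\mathrm{tp}_i(y)$ for $y>x$. If $\chi_{i+1}$ is an until formula, then $\theta_{i+1}$ holds at $x$ if and only if $\chi_{i+1}$ does.*

*Proof.* The first claim is clear for $i=m$. Assume it for $i-1$. In particular, $E_{i-1}(x)$ has length at most $\omega$. Call a position $y$ decisive if its label $\mathrm{tp}_{i-1}(y)$ is. The positions that are not decisive are those satisfying $\alpha\wedge\neg\beta$.

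The formula $\alpha\,\mathsf U\,\beta$ holds at a position exactly when there is a later decisive position and the nearest one has value $1$. For positions $y>x$, this is the tag supplied by Lemma 3.3. At $x$ itself it is the condition $\theta_i$, by Lemma 3.1. This also proves the second claim.

Now consider $\alpha\,\mathsf S\,\beta$ at a position $y>x$. If there is a decisive position strictly between $x$ and $y$, the truth value is the value of the last such position. If there is none, the truth value at $y$ is the same as at $x+1$. That is the value of $\beta\vee(\alpha\wedge\chi_i)$ at $x$, which is $b$ by the assumption on $\tau$. These are the tags supplied by Lemma 3.2. ∎

### 4.2. Verifying the guess

For each *until* formula $\chi_i$, take $\theta_i$ if $\tau_i=1$, and $\neg\theta_i$ if $\tau_i=0$. Let $\Phi_\tau$ be the conjunction of these. It is a future formula.

Apply the mirror image of the whole construction to obtain a past formula $\Pi_\tau$, with one conjunct for each *since* formula. Finally, write $\lambda_\tau$ for the conjunction of literals given by the first $m$ coordinates of $\tau$.

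We claim that

$$\lambda_\tau\wedge\Pi_\tau\wedge\Phi_\tau\ \text{ holds at }x\quad\Longleftrightarrow\quad\tau=\mathrm{tp}_n(x).$$

If $\tau=\mathrm{tp}_n(x)$, every conjunct holds, by Lemma 4.1 and its mirror image. Otherwise, let $i$ be the first coordinate in which the two differ. If $i\le m$, then $\lambda_\tau$ fails. If $i>m$, the lemma or its mirror image applies to the first $i-1$ coordinates, and shows that the conjunct for $\chi_i$ fails.

Since $\phi$ is a boolean combination of $\chi_1,\dots,\chi_n$, it is equivalent to the separated formula

$$\bigvee_{\tau\text{ making }\phi\text{ true}}\ \lambda_\tau\wedge\Pi_\tau\wedge\Phi_\tau.\tag{1}$$

### 4.3. The bounds

By Lemma 3.4(i), $d(E_i)\le i-m+1$. Hence $d(\theta_i)\le d(E_{i-1})\le t$, and (1) has depth at most $t$.

By Lemma 3.4(ii), every $E_i$ and every $\theta_i$ has dag-size at most $c^n2^{O(n)}$. Formula (1) has at most $2^n$ disjuncts, each containing at most $n$ formulas $\theta_i$ or their mirror images. This proves (a).

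For (b), replace each $E_{i-1}$ by the program given by Lemma 3.5 before using it. This changes neither the outputs nor the bound on depth. If the program had size $S$, then by Lemmas 3.5 and 3.4(iii), both $E_i$ and $\theta_i$ have size

$$O\big((n\log S)^2\cdot S\log S\big).$$

As long as $S\le2^{n^2}$, one step therefore multiplies the size by $O(n^8)$. Starting from size $2^{O(n)}$, at most $n$ such steps give size $2^{O(n\log n)}$. For large $n$ this stays below $2^{n^2}$, so the estimate applies at every step. The conjunctions and the disjunction in (1) contribute a further factor $O(n2^n)$. This proves (b).

For (c), observe that at a first position every *since* formula is false. Replace the maximal *since* subformulas of (1) by $\bot$. The result is a future formula that is initially equivalent to $\phi$ and satisfies the same bounds. ∎

## 5. Counter-free automata

Let $\mathcal A$ be a complete deterministic automaton over an alphabet $A$, with a set $Q$ of $N\ge2$ states and initial state $q_0$. It is *counter-free* if $q\cdot u^r=q$ implies $q\cdot u=q$, for all states $q$, words $u$ and integers $r\ge1$.

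In this section words have the form $a_1a_2\cdots$, and the atomic formulas are the letters of $A$. The automaton accepts nonempty finite words by final states, or $\omega$-words by a Muller condition.

**Theorem 5.1.** *The language of a counter-free deterministic automaton with $N$ states is defined by a future formula of size $|A|\cdot2^{O(N^3\log^2N)}$ and depth $O(N^3\log N)$.*

We deduce this from Theorem 2.1 and the following proposition.

**Proposition 5.2.** *There are past formulas $\sigma_q$, for $q\in Q$, such that $\sigma_q$ holds at $x$ if and only if $q_0\cdot a_1\cdots a_x=q$. Together they have $O(N^3\log N)$ distinct temporal subformulas.*

The proposition says that the run can be followed by a cascade of polynomially many flip-flops. Such a cascade still has exponentially many configurations, so this does not conflict with the lower bound of Maler and Pnueli [MP90].

*Proof of Theorem 5.1.* On finite words, acceptance says that some $\sigma_q$ with $q$ final holds at the last position. On $\omega$-words, it is a boolean combination of the formulas $\neg\mathsf F\neg\mathsf F\sigma_q$. Either condition adds $O(N)$ temporal subformulas.

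We may assume that the formulas refer to a letter only through its action on $Q$. Encode this action by $N\lceil\log N\rceil$ propositions. We then have a formula with $n=O(N^3\log N)$ basic subformulas. Apply Theorem 2.1(c), and replace each proposition by the corresponding disjunction of letters. ∎

### 5.1. Storing values

Call a function of the position, with finitely many values, *available* if it is determined by the current letter and by the truth values of the past formulas introduced so far. Any function of available functions is available, since we do not count boolean connectives.

Suppose a condition $W$ and a function $v$ with bits $v_1,\dots,v_r$ are available. Introduce the $r+1$ formulas

$$\mathsf PW\qquad\text{and}\qquad\neg W\ \mathsf S\ (W\wedge v_i)\quad(1\le i\le r).$$

They make available the value of $v$ at the last earlier position satisfying $W$, with a fixed default if there is none. We say that we have *stored* $v$. A case distinction allows the current position to be included. Taking $W=\top$ gives the value of $v$ at the previous position. Values at time $0$, before the first letter, will be constants and serve as the defaults.

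### 5.2. Proof of Proposition 5.2

For $k=N,N-1,\dots,1$ we make available sets $X_k(x)\subseteq Q$ of exactly $k$ states, such that

$$q_0\in X_k(0),\qquad X_k(x-1)\cdot a_x\subseteq X_k(x).\tag{2}$$

Then $X_1(x)$ contains just the current state, as required. We start with $X_N(x)=Q$. It suffices to pass from $X=X_k$ to $X_{k-1}$ using $O(N^2\log N)$ new temporal subformulas.

**The state to be removed.** We put $X_{k-1}(x)=X(x)\setminus\{e(x)\}$, with $e(x)$ defined as follows. Let $e(0)$ be any state of $X(0)$ other than $q_0$. Call $x\ge1$ a *reset* if $X(x-1)\cdot a_x\ne X(x)$.

- At a reset, let $e(x)$ be the least state of $X(x)\setminus(X(x-1)\cdot a_x)$, in a fixed order on $Q$.
- Elsewhere $a_x$ is a bijection from $X(x-1)$ to $X(x)$, and we put $e(x)=e(x-1)\cdot a_x$.

In both cases (2) is preserved. After storing the previous value of $X$, the resets and the values of $e$ at resets are available. It remains to make available the bijection induced by the letters read since the last reset.

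**The graph of bijections.** Consider the graph whose vertices are the $k$-element subsets of $Q$, with an edge $Y\xrightarrow{a}Y\cdot a$ whenever $a$ is injective on $Y$. A cycle at $Y$ permutes $Y$. Because $\mathcal A$ is counter-free, this permutation is the identity.

It follows that any two paths from $Y$ to $Y'$ within one strongly connected component induce the same bijection. To see this, append to both a common path from $Y'$ back to $Y$.

Give the components distinct numbers in $\{0,\dots,2^N-1\}$, so that the number never decreases along an edge. Let $\rho(x)$ be the number of the component of $X(x)$. Then $\rho$ can decrease only at a reset.

**Blocks.** For $0\le j\le N$, divide the times $0,1,2,\dots$ into intervals called *$j$-blocks*. A $j$-block starts at time $0$, at every reset, and wherever $\lfloor\rho/2^j\rfloor$ changes. The starts of $j$-blocks are available.

If the $j$-block containing $x$ starts at $s$, let $g_j(x):X(s)\to X(x)$ be the bijection induced by $a_{s+1}\cdots a_x$. It is described by $O(N\log N)$ bits. We make $g_j$ available by induction on $j$.

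A $0$-block stays within one component. So $g_0(x)$ is determined by $X(x)$ and $X(s)$, and it is enough to store $X$ at the start of each $0$-block.

Since $\rho$ is nondecreasing between resets, a $(j+1)$-block consists of one or two $j$-blocks. Let $s$ be the start of the $j$-block containing $x$. Composing maps from left to right, we have

$$g_{j+1}(x)=\begin{cases}g_j(x)&\text{if $s$ starts a $(j+1)$-block},\\ g_j(s-1)\cdot a_s\cdot g_j(x)&\text{otherwise.}\end{cases}$$

We therefore store the previous value of $g_j$. At the start $s$ of each $j$-block we then store which of the two cases applies and, in the second case, the map $g_j(s-1)\cdot a_s$. This makes $g_{j+1}$ available with $O(N\log N)$ new temporal subformulas.

Finally, $\lfloor\rho/2^N\rfloor$ is always $0$, so $N$-blocks start only at time $0$ and at resets. Store $e$ at these times. Applying $g_N(x)$ to the stored value gives $e(x)$. We have used $O(N^2\log N)$ temporal subformulas in passing from $k$ to $k-1$, and hence $O(N^3\log N)$ in all. ∎
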